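\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbB}{\mathbb B}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\Ahat}{\widehat A}
\DeclareMathOperator{\ad}{ad}
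\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[Riemann--Roch for singular symplectic varieties]
{Riemann--Roch theorems for quantizations of singular symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the smoothness hypothesis from the Riemann--Roch theorem of
Bressler, Nest and Tsygan. For any quantization of a normal complex space
with symplectic smooth locus, the trace density extends uniquely across the
singularities and satisfies a Riemann--Roch formula in Borel--Moore homology.
For every quantization of a quasi-projective variety with symplectic
singularities, the class in this formula is the direct image of
$e^\theta\frown\Ahat(Y)$. Here $Y$ is a $\bbQ$-factorial terminalization, and
the homology class $\Ahat(Y)$ does not depend on the quantization. As an
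application we extend the formula of Hitchin, Sawon and Nieper to projective
$\bbQ$-factorial terminal primitive symplectic varieties.
\end{abstract}

\maketitle

\section{Introduction}
We begin with the theorem of \cite{BNT1,BNT2} which we are going to extend.

\subsection{The Riemann--Roch theorem for symplectic deformations}
Let $M$ be a complex symplectic manifold of dimension $2d$. Let $\bbA$ be a
deformation quantization of $\cO_M$ over $\bbC[[t]]$, with characteristic
class $\theta$. A periodic cyclic cycle of the $\bbC$-algebra $\bbA$ gives a
cohomology class in two ways. One may apply $\iota:\bbA\to\bbA[t^{-1}]$ and
then the trace density $\tilde\mu_\bbA$. Or one may apply the symbol
$\sigma:\bbA\to\cO_M$ and then the Hochschild--Kostant--Rosenberg map
$\tilde\mu_\cO$. Theorem 4.6.1 of \cite{BNT1}, proved in \cite{BNT2}, is the
equality
\begin{equation}\label{eq:BNT}
\tilde\mu_\bbA\circ\iota=(\tilde\mu_\cO\circ\sigma)\smile\Ahat(TM)\,e^\theta
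\end{equation}
of morphisms in the derived category of sheaves on $M$. Here
$\Ahat(TM)=Td(TM)^{1/2}=1+c_2/24+\cdots$. We use the normalizations in which
\eqref{eq:BNT} holds as written. For cotangent bundles it yields the
Schapira--Schneiders formula for the microlocal Euler class.

There are now index theorems for symplectic Lie algebroids \cite{NT2}, for
gerbes \cite{BGNT} and for smooth Poisson manifolds \cite{DR,CFW}. The
constraints which \eqref{eq:BNT} imposes on quantizable sheaves are studied in
\cite{Ba,BG} and applied in \cite{MSY}. The published extensions to singular
spaces that we know of concern orbifolds \cite{PPT,RT,Vi}, where one can
compute in smooth charts. A general symplectic singularity has no such charts
and no symplectic resolution. The Hochschild homology of its quantizations is
discussed in \cite{ES}.

\subsection{The Riemann--Roch formula on a singular space}\label{ss:results}
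A \emph{symplectic space} will mean a connected, second countable, normal
complex space $X$ of dimension $2d$ with a holomorphic symplectic form
$\omega$ on $X_\reg$. No other condition is imposed on the singularities.

We shall need roots of $t$. Put $S=\bbC[[s]]$, $K=\bbC((s))$ and $t=s^N$. A
\emph{quantization of $X$ of level $N$} is an $s$-torsion free, $s$-adically
complete sheaf of $S$-algebras $\bbA$ with an isomorphism
$\bbA/s\bbA\cong\cO_X$, such that $\bbA|_{X_\reg}$ is locally isomorphic to
the Moyal--Weyl algebra with parameter $t$ in Darboux coordinates.
Isomorphisms of quantizations are required to induce the identity on $\cO_X$.
The setting of \eqref{eq:BNT} is $X$ smooth and $N=1$. To \emph{raise the
level} is to extend scalars to some $\bbC[[s^{1/e}]]$. Our constructions all
commute with this operation.

Let $\bbD_X$ be the Verdier dualizing complex with coefficients in $K$, so
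that $H^{-i}(X;\bbD_X)=H_i^\BM(X;K)$. Let $u$ be a variable of cohomological
degree $2$. The cyclic complexes below are defined in \ref{ss:chains}.

\begin{thm}\label{thm:A}
Let $\bbA$ be a quantization of a symplectic space $X$, and put
$\bbA_K=\bbA[s^{-1}]$.
\begin{enumerate}
\item The trace density on $X_\reg$ extends uniquely to a morphism
$\mu_\bbA:C_\bullet(\bbA_K)\to\bbD_X[-2d]$. This morphism has a canonical
periodic cyclic refinement $\tilde\mu_\bbA$.
\item There is a unique class
$\tau(\bbA)\in\bigoplus_{k=0}^dH^\BM_{4d-2k}(X;K)$ for which the diagram
\[
\begin{CD}
CC^\per_\bullet(\bbA/\bbC) @>{\sigma}>> CC^\per_\bullet(\cO_X)\\
@V{\iota}VV @VV{\tilde\mu_\cO\,\frown\,\tau(\bbA)}V\\
CC^\per_\bullet(\bbA_K) @>{\tilde\mu_\bbA}>> \bbD_X[-4d][u^{\pm1}]
\end{CD}
\]
commutes in the derived category of sheaves on $X$. Its restriction to
$X_\reg$ is $\Ahat(TX_\reg)\,e^{\theta(\bbA)}$.
\item Let $f:Y\to X$ be a proper surjective map of symplectic spaces,
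generically finite of degree $e$. Let $\bbB$ be a quantization of $Y$ of the
same level, and suppose that $f^{-1}\cO_X\to\cO_Y$ lifts to a map of
$S$-algebras $f^{-1}\bbA\to\bbB$. Then $f_*\tau(\bbB)=e\,\tau(\bbA)$.
\end{enumerate}
\end{thm}

Our second theorem identifies $\tau(\bbA)$. A \emph{symplectic variety}
\cite{Be} is a normal algebraic variety with an algebraic symplectic form on
its smooth locus which extends to a regular form on a resolution. Its
quantizations are understood in the analytic sense above.

\begin{thm}\label{thm:B}
Let $X$ be a quasi-projective symplectic variety which admits a quantization,
and let $\pi:Y\to X$ be a $\bbQ$-factorial terminalization.
\begin{enumerate}
\item After raising the level, every quantization $\bbA$ of $X$ is isomorphic
to $\pi_*\bbB$ for a quantization $\bbB$ of $Y$. The class $\theta(\bbB)$
extends uniquely from $Y_\reg$ to $H^2(Y;K)$.
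\item There is a class $\Ahat(Y)\in H^\BM_\bullet(Y;\bbC)$, which depends only
on $(Y,\omega)$ and restricts to $\Ahat(TY_\reg)$ on $Y_\reg$, such that for
all such $\bbA$ and $\bbB$
\[
\tau(\bbA)=\pi_*\bigl(e^{\theta(\bbB)}\frown\Ahat(Y)\bigr).
\]
\end{enumerate}
Quantizations exist whenever $X$ is affine or projective.
\end{thm}

If $X$ has a projective symplectic resolution, this expresses $\tau(\bbA)$
through Chern classes and $\theta$, for all quantizations of $X$. For singular
$Y$ the class $\Ahat(Y)$ extends the square root of the Todd class across the
singularities. For projective primitive symplectic $Y$ we compute its degree
and all its intersection numbers with $H^2(Y)$ in Theorem \ref{thm:HS}. This
determines it completely when the singularities are isolated. In general we
have no description of $\Ahat(Y)$ that avoids quantization, and we do not know
whether it is rational.

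Formula \eqref{eq:BNT} is used in the proofs and is not reproved here. We now
describe the other ingredients.

\subsubsection{}
A morphism to $\bbD_X[-2d]$ is a linear form on $H_c^{2d}$. Any sheaf of
$\bbA$-modules, restricted to an analytic subset, has no compactly supported
cohomology above the \emph{complex} dimension of that subset. So $H^{2d}_c$ of
the Hochschild complex is unchanged when the singular locus is removed. This
gives the trace density, without computing Hochschild homology at the singular
points.

\subsubsection{}
As in \cite{NT1,BNT2}, the Riemann--Roch formula is governed by the image of
the cycle $1$. On a singular space the reduction to this cycle requires an
analytic form of a theorem of Feigin and Tsygan \cite{FT}, which we prove in
the Appendix.

\subsubsection{}
Formal geometry is not available at a singular point. We compare
quantizations with each other instead. Two quantizations of $Y$ differ by a
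connection with central curvature. A computation in a free algebra shows that
$\tau$ is then multiplied by the exponential of the curvature.

\subsubsection{}
For filtered quantizations of conical affine $X$, the passage from $X$ to $Y$
is due to Losev \cite{Lo}, following Namikawa's work on Poisson deformations
\cite{Na1}. Like these authors, we use the Kleinian singularities in
codimension two. We have no grading, so roots of $t$ are needed, and the local
lifts have to be chosen compatibly.

\section{Hochschild chains and trace densities}

Throughout, $\bbA$ is a quantization of a symplectic space $X$, and
$\bbA_m=\bbA/s^m\bbA$. All our spaces have finite cohomological dimension.
Hence the hypercohomology spectral sequences converge, and Verdier duality
holds, for unbounded complexes \cite{Sp}.

\subsection{Quantizations of normal spaces}
An $S$-linear derivation of the Moyal--Weyl algebra is locally of the form
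$t^{-1}\ad a$. Indeed, its reduction modulo $s$ is a locally Hamiltonian
vector field, and one continues by successive approximation. Put
\[
\fg=\frac st\,\bbA,\qquad \fz=\frac st\,S .
\]
Then the sheaf of automorphisms of $\bbA|_{X_\reg}$ is $\exp(\fg/\fz)$. In
particular, automorphisms act on $\bbA_m$ by differential operators.

\begin{lemma}\label{lem:basic}
Let $V\subset X$ be a Stein open set.
\begin{enumerate}
\item The sheaves $\bbA_m$ and $\bbA$ are acyclic on $V$, and
$\bbA(V)\to\bbA_m(V)$ is onto.
\item Sections of $\bbA_m$ and of $\bbA$ extend uniquely across analytic
subsets of codimension at least two.
\item $\bbA_m(V)$ is naturally a nuclear Fr\'echet algebra. The ideals
$s^i\bbA_m(V)$ are closed, and their successive quotients are $\cO(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Cartan's Theorem B and the Mittag-Leffler argument. Part
(2) holds for $\cO_X$ by normality. It follows for $\bbA_m$ by the five lemma,
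and for $\bbA$ by passing to the limit.

For (3), cover $V_\reg$ by countably many charts $V_i$ on which $\bbA$ is
standard. By (2), $\bbA_m(V)=\bbA_m(V_\reg)$ is a closed subspace of
$\prod_i\cO(V_i)^m$, and the product is continuous. The ideal $s^i\bbA_m(V)$
is the kernel of the map to $\bbA_i(V)$, so it is closed. The last assertion
follows from (1) and the open mapping theorem.
\end{proof}

By (2), commutators in $\bbA$ are divisible by $t$ on all of $X$. So $\fg$ is
a sheaf of pronilpotent Lie algebras on $X$, with centre $\fz$.

\subsection{Completed chains}\label{ss:chains}
Let $C_p(\bbA_m/\bbC)$ be the sheaf associated to
$V\mapsto\bbA_m(V)^{\hot(p+1)}$, for $V$ Stein. Define $C_p(\cO_X)$ in the
same way. It is the sheaf-theoretic restriction of $\cO_{X^{p+1}}$ to the
diagonal. It is acyclic on Stein open sets, because a Stein subvariety has a
basis of Stein neighbourhoods \cite{Si}.

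The product $\hot$ is exact on nuclear Fr\'echet spaces. Hence
$C_p(\bbA_m/\bbC)$ is flat over $\bbC[s_0,\dots,s_p]/(s_0^m,\dots,s_p^m)$,
with fibre $C_p(\cO_X)$. Let $C_p(\bbA_m)$ be its quotient by the elements
$s_i-s_0$. Put
\[
C_\bullet(\bbA/\bbC)=\varprojlim C_\bullet(\bbA_m/\bbC),\quad
C_\bullet(\bbA)=\varprojlim C_\bullet(\bbA_m),\quad
C_\bullet(\bbA_K)=C_\bullet(\bbA)[s^{-1}].
\]
The transition maps are onto, and their kernels are acyclic on Stein open
sets. So these limits are also homotopy limits.

From now on we use normalized chains, with $C_p$ in cohomological degree $-p$
and with the usual differentials $b$ and $B$. For a mixed complex $C_\bullet$
we put, with differential $b+uB$,
\[
CC_\bullet=C_\bullet[u^{\pm1}]/uC_\bullet[u],\qquad
CC^\per_\bullet=\holim_k\,C_\bullet[u^{\pm1}]/u^kC_\bullet[u].
\]
The uncompleted Hochschild and cyclic complexes map to these ones. Theorem
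\ref{thm:A} therefore applies to uncompleted cycles as well.

\subsection{The trace density on a manifold}\label{ss:smooth}
For a section $a$ of $\bbA$, let $L_a$ be the action of $\ad a$ on
$C_\bullet(\bbA)$, and let
\[
i_a(a_0\otimes\dots\otimes a_p)=\sum_{j=0}^p(-1)^{j+1}
a_0\otimes\dots\otimes a_j\otimes a\otimes a_{j+1}\otimes\dots\otimes a_p .
\]
These operators satisfy the standard relations
\begin{equation}\label{eq:cartan}
[b,i_a]=L_a,\quad [B,i_a]=[i_a,i_{a'}]=0,\quad
[L_a,i_{a'}]=i_{[a,a']},\quad i_1=0 .
\end{equation}

Suppose that $X$ is smooth. In a Darboux chart let $E$ be the span of the
coordinates. By \eqref{eq:cartan}, the formula
$a\otimes e_1\wedge\dots\wedge e_p\mapsto i_{e_1}\cdots i_{e_p}a$ defines a
chain map from the Koszul complex $\bbA\otimes\bigwedge^\bullet E$ to
$C_\bullet(\bbA)$. It is a quasi-isomorphism modulo $s$ by the
Hochschild--Kostant--Rosenberg theorem, hence a quasi-isomorphism. The Koszul
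complex is $(\Omega^\bullet[[s]],t\,d)[2d]$. So the cohomology of
$C_\bullet(\bbA_K)$ is a local system of rank one over $K$, placed in degree
$-2d$. This local system is also the highest cohomology sheaf of
$CC_\bullet(\bbA_K)$.

It is generated by the cycle $u^{-d}\cdot1$. For $N=1$ this is the degree zero
part of \eqref{eq:BNT}. The assertion is local, so it follows for all $N$ by
extension of scalars. We obtain the truncation morphism
\begin{equation}\label{eq:trunc}
\mu_\bbA:CC_\bullet(\bbA_K)\longrightarrow K_X[2d]=\bbD_X[-2d],
\qquad u^{-d}\cdot 1\longmapsto1 .
\end{equation}

For $N=1$, the Koszul complex shows that $C_\bullet(\bbA_K)$ maps
quasi-isomorphically to the formally completed complex of \cite{BNT1}. The
restriction of \eqref{eq:trunc} to $C_\bullet(\bbA_K)$ is the trace density
defined there. The periodic trace density of \cite{BNT1} is $u$-linear and
preserves the filtration by powers of $u$. It is therefore given by
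\begin{equation}\label{eq:mutilde}
\tilde\mu_\bbA(x)=\sum_{k\in\bbZ}\mu_\bbA(u^{k-d}x)\,u^{-k},
\end{equation}
where $u^{k-d}x$ is first projected to $CC_\bullet$.

\subsection{Cohomological dimension}

\begin{lemma}\label{lem:cd}
Let $T\subset X$ be a locally closed analytic subset of dimension at most $k$,
and let $\cF$ be any sheaf of $\bbA|_T$-modules. Then $H^i_c(T;\cF)=0$ for
$i>k$.
\end{lemma}
\begin{proof}
By the exact sequence of a closed subset and induction on $k$, we may assume
that $T$ is a manifold of dimension $k$. The sheaf $\cF$ is a quotient of a
direct sum of sheaves $\bbA_P$. Here $P$ is an open polydisc, relatively
compact in a chart of $T$, and $\bbA_P$ is the extension by zero of $\bbA|_P$.
The functor $H^i_c(T;-)$ commutes with direct sums and vanishes for $i>2k$. By
descending induction on $i$, it suffices to treat $\cF=\bbA_P$.

For a disc $\Delta$ there is an exact sequence
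$0\to\bbC_\Delta\to\bbC_{\overline\Delta}\to\bbC_{\partial\Delta}\to0$. Taking
products, we get a right resolution of $\bbA_P$ of length $k$ by finite sums
of sheaves $\bbA_F$, where $F$ is a product of closed discs and circles. Each
$F$ has a basis of Stein neighbourhoods in $T$, and hence in $X$ by \cite{Si}.
By Lemma \ref{lem:basic}, $H^i(F;\bbA)=0$ for $i>0$. The claim follows.
\end{proof}

\subsection{The trace density on a singular space}

\begin{prop}\label{prop:ext}
In the commutative square
\[
\begin{CD}
H^{2d}_c(X_\reg;C_\bullet(\bbA_K)) @>>> H^{2d}_c(X;C_\bullet(\bbA_K))\\
@VVV @VVV\\
H^{2d}_c(X_\reg;CC_\bullet(\bbA_K)) @>>> H^{2d}_c(X;CC_\bullet(\bbA_K))
\end{CD}
\]
all maps are isomorphisms of one-dimensional $K$-vector spaces.
\end{prop}
\begin{proof}
Both complexes lie in degrees $\le0$. Their terms are $\bbA$-modules, by
multiplication on the first tensor factor. The differentials are not
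$\bbA$-linear, but we only apply Lemma \ref{lem:cd} term by term. It shows
that both complexes have $H^i_c(T;-)=0$ for $i>\dim T$.

The singular locus has dimension at most $2d-2$, so the horizontal maps are
bijective. The cone of $C_\bullet\to CC_\bullet$ is $CC_\bullet[2]$, whose
$H^i_c$ vanishes for $i>2d-2$. So the vertical maps are bijective. Finally,
$X_\reg$ is connected, and the upper left group is $H^{4d}_c(X_\reg;K)=K$.
\end{proof}

Verdier duality gives $\Hom_K(\cF,\bbD_X[-2d])=H^{2d}_c(X;\cF)^*$, compatibly
with restriction to open sets. Hence \eqref{eq:trunc} extends uniquely from
$X_\reg$ to a morphism
\[
\mu_\bbA:CC_\bullet(\bbA_K)\to\bbD_X[-2d],
\]
and the same holds for its restriction to $C_\bullet(\bbA_K)$. We define
$\tilde\mu_\bbA$ by \eqref{eq:mutilde}. This proves part (1) of Theorem
\ref{thm:A}.

\section{The Riemann--Roch theorem}

\subsection{The Riemann--Roch class}
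Put
\[
\tau_k(\bbA)=\mu_\bbA(u^{k-d}\cdot1)\in H^\BM_{4d-2k}(X;K),\qquad
\tau(\bbA)=\sum_k\tau_k(\bbA).
\]
Then $\tau_0(\bbA)=[X]$. For $k>d$ the cycle $u^{k-d}\cdot1$ is zero in
$CC_\bullet$, so $\tau_k(\bbA)=0$. We define $\theta(\bbA)\in H^2(X_\reg;K)$
to be the restriction of $\tau_1(\bbA)$. At level one this is the usual
characteristic class, by \eqref{eq:BNT}.

\begin{proof}[Proof of Theorem \ref{thm:A}(2)]
The cycle $1$ and the symbol give morphisms
\[
\bbC_X[u^{\pm1}]\longrightarrow CC^\per_\bullet(\bbA/\bbC)
\xrightarrow{\ \sigma\ }CC^\per_\bullet(\cO_X).
\]
Both are isomorphisms, by Lemma \ref{lem:goodwillie} and Proposition
\ref{prop:FT}. We define $\tilde\mu_\cO$ to be the inverse of their
composition. On a manifold this is the Hochschild--Kostant--Rosenberg map,
since the latter sends $1$ to $1$.

A morphism with source $CC^\per_\bullet(\bbA/\bbC)\cong\bigoplus_j\bbC_Xu^j$
is determined by the images of the classes $u^j$. By \eqref{eq:mutilde}, both
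compositions in the diagram send $u^j$ to $\sum_k\tau_k(\bbA)u^{j-k}$. This
proves commutativity, and taking $j=0$ proves uniqueness.

The formula for $\tau(\bbA)|_{X_\reg}$ is \eqref{eq:BNT} if $N=1$. For other
levels it is Proposition \ref{prop:smooth} below, and it will not be used
before that point.
\end{proof}

\subsection{Proper maps}

\begin{proof}[Proof of Theorem \ref{thm:A}(3)]
Choose $U\subset X_\reg$, the complement of a proper analytic subset of $X$,
over which $f$ is an unramified covering. Over $U$ the map
$f^{-1}\bbA\to\bbB$ is an isomorphism of quantizations.

Let $V\subset X$ and $V'\subset f^{-1}V$ be Stein. The map
$\bbA_m(V)\to\bbB_m(V')$ becomes continuous after composition with the
continuous injection $\bbB_m(V')\to\bbB_m(V'\cap f^{-1}U)$. It is therefore
continuous, by the closed graph theorem. So it induces a map of completed
chains. As $f$ is proper, we get
\[
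f^*:H^\bullet_c(X;CC_\bullet(\bbA_K))\to H^\bullet_c(Y;CC_\bullet(\bbB_K)).
\]
Let $T_\bbA$ and $T_\bbB$ be the linear forms on $H_c^{2d}$ which correspond
to $\mu_\bbA$ and $\mu_\bbB$. The normalization \eqref{eq:trunc} is intrinsic,
so $T_\bbB f^*=e\,T_\bbA$ on classes with compact support in $U$. By
Proposition \ref{prop:ext}, every class of degree $2d$ is of this kind. It
remains to apply the equality to $\alpha\,u^{k-d}\cdot 1$, where
$\alpha\in H_c^{4d-2k}(X;K)$.
\end{proof}

\subsection{Euler classes of perfect complexes}
Let $\cM$ be a perfect complex of $\bbA$-modules supported on a closed set
$\Lambda$, and put $\sigma\cM=\cO_X\otimes^{\mathbb L}_\bbA\cM$. The complex
$\cM$ has a Chern character in negative cyclic homology with supports. It is
natural in the algebra and lifts the Euler class $\Eu_\Lambda(\cM)$ in
Hochschild homology; see \cite[Theorem 2.1.1]{BNT1} and \cite{Ke}. As in
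\cite{BNT1}, let $ch_\Lambda(\sigma\cM)\in H^{\mathrm{ev}}_\Lambda(X;\bbC)$ be
the image under $\tilde\mu_\cO$ of the Chern character of $\sigma\cM$. We
obtain a singular form of the Schapira--Schneiders formula.

\begin{cor}
The class $ch_\Lambda(\sigma\cM)\frown\tau(\bbA)\in H^\BM_\bullet(\Lambda;K)$
has no components of degree less than $2d$. Its component of degree $2d$ is
$\mu_\bbA(\Eu_\Lambda(\cM))$.
\end{cor}
\begin{proof}
Let $x$ be the Chern character of $\cM$. By Theorem \ref{thm:A}(2), the
component of degree $2d-2j$ is $\mu_\bbA(u^jx)$. Since $x$ is a negative
cyclic class, the image of $u^jx$ in $CC_\bullet$ is zero for $j>0$. For $j=0$
it is the image of the Euler class.
\end{proof}

\section{Comparison of quantizations}

We shall use the following theorem of Nest and Tsygan \cite[Theorem 1.3]{NT2}.
If $M$ is a symplectic manifold and $H^i(M;\bbC)\to H^i(M;\cO)$ is onto for
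$i=1,2$, then $M$ has a quantization of level one. If moreover
$H^1(M;\cO)=H^2(M;\cO)=0$, then every class in $t^{-1}[\omega]+H^2(M)[[t]]$ is
the characteristic class of such a quantization.

\subsection{Connections with central curvature}
Embed the topological space $X$ as a closed subset of some $\mathbb R^n$. Let
$\cA^\bullet$ be the sheaf-theoretic restriction to $X$ of the complex of
smooth complex-valued forms on $\mathbb R^n$. It is a bounded soft resolution
of $\bbC_X$. For an $s$-adically complete sheaf $\cF$ put
\[
\cA^\bullet\hot\cF=\varprojlim_m\cA^\bullet\otimes_\bbC\cF/s^m\cF .
\]
Suppose that $\cF$ is one of $\bbA$, $\fg$, $\fz$, $C_p(\bbA)$. Then $\cF$ is
the homotopy limit of its truncations, so $\cA^\bullet\hot\cF$ is a soft
resolution of $\cF$.

A \emph{twisting form} is a section $\gamma\in\Gamma(X;\cA^1\hot\fg)$ whose
curvature $c=d\gamma+\frac12[\gamma,\gamma]$ lies in $\cA^2\hot\fz$. By the
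Bianchi identity, $c$ defines a class $[c]\in H^2(X;\fz)\subset H^2(X;K)$. Let
$\bbA^\gamma\subset\cA^0\hot\bbA$ be the kernel of $d+\ad\gamma$.

\begin{lemma}\label{lem:MC}
\leavevmode
\begin{enumerate}
\item If $H^1(X;\cO)=0$ and $[c]=0$, then $\bbA^\gamma=e^{\ad h}\bbA$ for some
$h\in\Gamma(X;\cA^0\hot\fg)$. In particular, $\bbA^\gamma$ is always a
quantization locally isomorphic to $\bbA$.
\item Let $E\subset H^2(X;\bbC)$ be a subspace which maps onto $H^2(X;\cO)$.
For every $\beta\in H^2(X;\fz)$ there is a twisting form with
$[c]\in\beta+\frac stE[[s]]$.
\item Suppose that the sheaf of automorphisms of $\bbA$ is $\exp(\fg/\fz)$, as
it is when $X$ is smooth. Then every quantization locally isomorphic to $\bbA$
is isomorphic to some $\bbA^\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Subtracting a central form from $\gamma$, we may assume that $c=0$. The
leading coefficient of $\gamma$ in $s$ is then a closed section of
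$\cA^1\otimes\cO_X$. It is exact, so a gauge transformation removes it. We
repeat this step, and the transformations converge $s$-adically. Both
hypotheses hold on contractible Stein open sets, which gives the last
assertion.

(2) Start with $\gamma=0$ and a closed central form $c$ representing $\beta$.
The error $r=d\gamma+\frac12[\gamma,\gamma]-c$ satisfies $dr+[\gamma,r]=0$. So
its leading coefficient is a closed section of $\cA^2\otimes\cO_X$. This
section is the sum of an exact one and a closed scalar form with class in $E$.
Correct $\gamma$ and $c$ accordingly, and repeat.

(3) The transition maps form a cocycle with values in $\exp(\fg/\fz)$. The
larger sheaf of groups $\exp(\cA^0\hot(\fg/\fz))$ has a complete filtration
whose quotients are $\cA^0$-modules. In it the cocycle is therefore a
coboundary $h_i^{-1}h_j$. The forms $-dh_i\,h_i^{-1}$ glue to a flat section
of $\cA^1\hot(\fg/\fz)$. Any lift of this section to $\cA^1\hot\fg$ is a
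twisting form with the required property.
\end{proof}

\subsection{The effect of a twist}
The operator $e^{i_\gamma}$ in the next proof is familiar from the
construction of trace densities out of Fedosov connections, as in \cite{FFS}.

\begin{thm}\label{thm:twist}
There is a universal constant $\epsilon\ne0$ such that
\[
\tau(\bbA^\gamma)=e^{\epsilon[c]}\frown\tau(\bbA)
\]
for every quantization $\bbA$ of a symplectic space and every twisting form
$\gamma$. In particular,
$\theta(\bbA^\gamma)=\theta(\bbA)+\epsilon[c]|_{X_\reg}$.
\end{thm}
\begin{proof}
\emph{Step 1: a map between the cyclic complexes.}
Let $\mathcal C=(\cA^\bullet\hot C_\bullet(\bbA))[s^{-1}]$. With the
differentials $d+b$ and $B$, this is a mixed complex quasi-isomorphic to
$C_\bullet(\bbA_K)$. For a form $\alpha$ put $L_{\alpha a}=\alpha L_a$ and
$i_{\alpha a}=(-1)^{|\alpha|}\alpha\,i_a$. The operator $i_\gamma$ is
nilpotent, since $\cA^\bullet$ is bounded. Put $D=d+b+uB$. By
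\eqref{eq:cartan},
\[
[D,i_\gamma]=L_\gamma-i_{d\gamma},\qquad
[L_\gamma,i_\gamma]=-i_{[\gamma,\gamma]},\qquad i_c=0 .
\]
Hence $e^{-i_\gamma}De^{i_\gamma}=D+L_\gamma$.

The inclusion $\bbA^\gamma\subset\cA^0\hot\bbA$ induces a map of mixed
complexes from $C_\bullet(\bbA^\gamma_K)$ to $(\mathcal C,d+L_\gamma+b,B)$. It
is defined on completed chains because, by Lemma \ref{lem:MC}(1), it is
locally $e^{L_h}$. Composing it with $e^{i_\gamma}$, we get a morphism
\[
\Phi:CC_\bullet(\bbA^\gamma_K)\to CC_\bullet(\bbA_K)
\]
in the derived category. It sends $u^j\cdot1$ to $u^je^{i_\gamma}(1)$.

\emph{Step 2: the class of $e^{i_\gamma}(1)$.}
Let $F$ be the free associative algebra over $\bbC[c]$ on one generator
$\gamma$, where $\deg\gamma=1$ and $\deg c=2$. Give it the differential
$d\gamma=c-\gamma^2$, $dc=0$. Its normalized Hochschild complex over $\bbC[c]$
is a sum of finite-dimensional pieces $C_{(w)}$. The weight $w$ is the number
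of occurrences of $\gamma$ plus twice the exponent of $c$. The operators $b$
and $B$ preserve the weight, and $d$ raises it by one.

Consider $\prod_wC_{(w)}[u^{\pm1}]$ with the differential $D$. The chains not
involving $\gamma$ form a subcomplex with zero differential. The quotient is
acyclic. To see this, it suffices by completeness to treat each weight with
the differential $b+uB$. The derivation which counts the occurrences of
$\gamma$ acts invertibly on the quotient. But any derivation is null-homotopic
once $u$ is inverted, by Rinehart's formula \cite[\S4.1]{Lod}.

So the cycle $e^{i_\gamma}(1)$ is homologous to $f(c/u)\cdot1$, for a
universal power series $f$ with $f(0)=1$. Substitute the actual forms $\gamma$
and $c$. This kills the terms of weight greater than $n$, and gives the same
relation in $\mathcal C[u^{\pm1}]$.

By Proposition \ref{prop:ext}, $\mu_\bbA\circ\Phi=\kappa\,\mu_{\bbA^\gamma}$
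for some $\kappa\in K$. Evaluating on the cycles $u^{k-d}\cdot1$, we find
$\kappa\,\tau(\bbA^\gamma)=f([c])\frown\tau(\bbA)$. The components of degree
$4d$ show that $\kappa=1$.

\emph{Step 3: the series $f$.}
Put $\epsilon=f'(0)$. Step 2 gives
$\theta(\bbA^\gamma)=\theta(\bbA)+\epsilon[c]|_{X_\reg}$. Now take
$X=T^*\mathbb P^r$ and $N=1$. Here $H^i(X;\cO)=0$ for $i>0$. By Lemma
\ref{lem:MC}(2) we can choose $[c]$ to be the hyperplane class. Then
\eqref{eq:BNT} gives $f([c])=e^{\epsilon[c]}$, that is,
$f(x)\equiv e^{\epsilon x}$ modulo $x^{r+1}$. Since $r$ is arbitrary,
$f(x)=e^{\epsilon x}$. Finally $\epsilon\neq0$, by Lemma \ref{lem:MC}(3) and
because $T^*\mathbb P^r$ has quantizations with different characteristic
classes.
\end{proof}

Together with Lemma \ref{lem:MC}, this gives the familiar classification at
every level.

\begin{cor}\label{cor:class}
Let $\bbA$ be a quantization of a manifold $M$, and let $\bbA'$ range over the
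quantizations of $M$ of the same level. Then $\theta(\bbA')-\theta(\bbA)$ lies
in $H^2(M;\fz)$. If $H^1(M;\cO)=0$, this class determines $\bbA'$ up to
isomorphism. If $H^2(M;\cO)=0$, it takes all values.
\end{cor}

\subsection{The class $\Ahat(Y)$}
Let $V$ be a Stein Cohen--Macaulay space and $Z\subset V$ an analytic subset
of codimension at least $4$. Vanishing of local cohomology gives
\begin{equation}\label{eq:depth}
H^1(V\setminus Z;\cO)=H^2(V\setminus Z;\cO)=0 .
\end{equation}
In this subsection $Y$ is a Cohen--Macaulay symplectic space whose singular
locus has codimension at least $4$. By \eqref{eq:depth}, the direct image of a
quantization of $Y_\reg$ is a quantization of $Y$.

Let $V$ be a small contractible Stein neighbourhood of a point of $Y$. An
invertible function on $V_\reg$ extends to $V$, so it has a logarithm. The
exponential sequence and \eqref{eq:depth} give $H^1(V_\reg;\bbZ)=0$. The
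homology of $V_\reg$ is finitely generated, so $H^1(V_\reg;-)$ vanishes with
coefficients in any $\bbC$-vector space. It follows that
$H^2(Y;K)\to H^2(Y_\reg;K)$ is injective. It also follows, by Lemma
\ref{lem:basic}(2), that the sheaf of automorphisms of a quantization of $Y$
is $\exp(\fg/\fz)$.

\begin{thm}\label{thm:Ahat}
Let $\bbB$ be a quantization of $Y$ such that $\theta(\bbB)\in H^2(Y;K)$. Then
the class
\[
\Ahat(Y)=e^{-\theta(\bbB)}\frown\tau(\bbB)
\]
does not depend on $\bbB$, and it lies in $H^\BM_\bullet(Y;\bbC)$.
\end{thm}
\begin{proof}
Let $\bbB'$ be another such quantization. We may assume that the two levels
are equal. For $V$ as above, both $\theta(\bbB)$ and $\theta(\bbB')$ vanish on
$V_\reg$. By Corollary \ref{cor:class} and \eqref{eq:depth}, the two
quantizations are isomorphic on $V_\reg$. By Lemma \ref{lem:basic}(2) they are
isomorphic on $V$. So $\bbB'\cong\bbB^\gamma$ by Lemma \ref{lem:MC}(3), and
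Theorem \ref{thm:twist} gives
$\tau(\bbB')=e^{\theta(\bbB')-\theta(\bbB)}\frown\tau(\bbB)$. This is the
first assertion.

Let $\phi$ be the automorphism $s\mapsto s+s^2$ of $S$. Then $\phi(t)=vt$ with
$v\in1+sS$. The Moyal--Weyl algebras with parameters $t$ and $vt$ are
isomorphic, through the Taylor expansion of $(x,\xi)\mapsto(x,v\xi)$. So the
base change of $\bbB$ along $\phi$ is again a quantization of $Y$. Its classes
are $\phi(\tau(\bbB))$ and $\phi(\theta(\bbB))$. By the first assertion, the
linear form $\Ahat(Y):H_c^\bullet(Y;\bbC)\to K$ takes values fixed by $\phi$.
Since $\phi(s^k)=s^k+ks^{k+1}+\cdots$, the only fixed elements are the
constants.
\end{proof}

It remains to check that on a manifold this is the usual class. That does not
follow at once from \eqref{eq:BNT}, because we have not assumed that a
quantization of level one exists.

\begin{prop}\label{prop:smooth}
If $\bbB$ is a quantization of a manifold $M$, of any level, then
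$\tau(\bbB)=\Ahat(TM)\,e^{\theta(\bbB)}$.
\end{prop}
\begin{proof}
Put $a(M)=\Ahat(M)\,\Ahat(TM)^{-1}\in H^{\mathrm{ev}}(M;\bbC)$. This class is
compatible with restriction to open sets. If $M$ is Stein it has a
quantization of level one, so $a(M)=1$ by \eqref{eq:BNT}.

Let $\bbB'$ be a quantization of a manifold $M'$, of the same level. The
products of the transition maps of $\bbB$ and $\bbB'$ define a quantization
$\bbB''$ of $M\times M'$. By truncation, the mixed complex
$C_\bullet(\bbB_K)\boxtimes C_\bullet(\bbB'_K)$ is quasi-isomorphic to
$K[2d+2d']$. Under this identification the cycle $1\otimes1$ corresponds to
$\tau(\bbB)\times\tau(\bbB')$. The shuffle and cyclic shuffle products
\cite[\S4.3]{Lod} give a $u$-linear map from the cyclic complex of this mixed
complex to $CC_\bullet(\bbB''_K)$, sending $u^j(1\otimes1)$ to $u^j\cdot1$.
This map commutes with the normalized truncations \eqref{eq:trunc}. Hence
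$\tau(\bbB'')=\tau(\bbB)\times\tau(\bbB')$, and
$a(M\times M')=a(M)\times a(M')$.

The complex conjugate of $\bbB$ is a quantization of the conjugate manifold
$\overline M$. The diagonals of $M\times\overline M$ and of
$M\times M\times\overline M$ are closed totally real submanifolds, so they
have Stein neighbourhoods. Restricting to the diagonals, we get
$a(M)\,a(\overline M)=1$ and $a(M)^2\,a(\overline M)=1$. Hence $a(M)=1$.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\section{Quantizations of symplectic varieties}

\subsection{Review of terminalizations}\label{ss:term}
Let $X$ be a quasi-projective symplectic variety. By \cite{BCHM} it has a
$\bbQ$-factorial terminalization. This is a projective crepant birational map
$\pi:Y\to X$ with $Y$ terminal and $\bbQ$-factorial. We use the following
facts from \cite{Be,Ka,Na1}; see also \cite[\S2]{Lo}.
\begin{itemize}
\item $Y$ is a symplectic variety whose singular locus has codimension at
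least $4$. The map $\pi$ is an isomorphism over $X_\reg$.
\item $X$ and $Y$ have rational singularities. So they are Cohen--Macaulay,
and $R\pi_*\cO_Y=\cO_X$.
\item There is a closed subvariety $Z\subset X$ of codimension at least $4$,
with $\pi^{-1}Z$ of codimension at least $2$, which has the following
property. Near a singular point of $X\setminus Z$, the map $\pi$ is
analytically and symplectically isomorphic to
$\widetilde\Sigma\times\bbC^{2d-2}\to\Sigma\times\bbC^{2d-2}$. Here
$\Sigma=\bbC^2/\Gamma$ is a Kleinian singularity and $\widetilde\Sigma$ is its
minimal resolution.
\end{itemize}
By the second fact, $\pi_*$ takes quantizations of $Y$ to quantizations of
$X$.

The next lemma is close to results of \cite[\S12.1]{KM} and \cite{Na2}. We
include a proof which covers the quasi-projective case.

\begin{lemma}\label{lem:H2}
The map $H^2(Y;\bbQ)\to H^2(Y_\reg;\bbQ)$ is onto.
\end{lemma}
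\begin{proof}
Let $g:Y'\to Y$ be a projective resolution which is an isomorphism over
$Y_\reg$. The singular locus has codimension greater than $2$, so
$H^2(Y_\reg)=IH^2(Y)$. By the decomposition theorem, $H^2(Y')\to H^2(Y_\reg)$
is onto.

The singularities are rational, so the exponential sequence gives
$R^1g_*\bbZ=0$ and $R^2g_*\bbZ=R^1g_*\cO^\times$. By the Leray spectral
sequence and constructibility, there are finitely many points $y_i$ for which
\[
H^2(Y)\to H^2(Y')\xrightarrow{\ \rho\ }\bigoplus_iH^2(g^{-1}y_i)
\]
is exact. The last group is spanned by Chern classes of line bundles, so it is
pure of type $(1,1)$. Let $\overline{Y'}$ be a smooth projective
compactification of $Y'$. By strictness of the weight filtration, the image of
$\rho$ is the image of $H^2(\overline{Y'})$. By semisimplicity of polarized
Hodge structures, it is the image of the Hodge classes, that is, of the
divisor classes.

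Since $Y$ is $\bbQ$-factorial, a divisor class on $Y'$ is the sum of a class
from $H^2(Y)$ and a combination of exceptional divisors. So $H^2(Y')$ is
spanned by $H^2(Y)$ and the exceptional divisors. The latter restrict to zero
on $Y_\reg$.
\end{proof}

\subsection{Kleinian singularities}\label{ss:klein}
Let $\fh=H^2(\widetilde\Sigma;\bbC)$, let $W$ be the Weyl group, and let
$q:\fh\to\fh/W$ be the quotient map. We identify $\fh/W$ with $\bbC^r$, where
$r=\dim\fh$. Write $\bbC[[\lambda]]$ and $\bbC[[p]]$ for the completed local
rings of $\fh$ and $\fh/W$ at the origin. We use the following results; see
\cite{BK}, \cite[\S3]{BPW}, \cite[\S3]{Lo} and \cite[\S3]{Na1}.
\begin{itemize}
\item The universal symplectic deformation of $\widetilde\Sigma$ has a
canonical algebraic quantization $\widetilde Q$, which is flat over
$\bbC[[\lambda,\hbar]]$. Its specialization at $\hbar=t$ and
$\lambda\in t\fh[[t]]$ has characteristic class $\lambda/t$. (We scale
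$\lambda$ to match our normalization.)
\item The algebra $\Gamma(\widetilde\Sigma;\widetilde Q)$ is the base change
along $q$ of a flat complete algebra $Q$ over $\bbC[[p,\hbar]]$. The quotient
$Q/\hbar Q$ is the formal semiuniversal deformation of $\Sigma$.
\end{itemize}
We also use the theorem of Alev and Lambre \cite{AL} that
$\bbC[\Sigma]/\{\bbC[\Sigma],\bbC[\Sigma]\}$ has dimension $r$.

On the smooth varieties $\widetilde\Sigma$ and $\Sigma_\reg$, the algebras
$\widetilde Q$ and $Q$ are given locally by bidifferential star products,
glued by differential operators. So they define sheaves in the analytic
topology. By the quantum Darboux lemma, these sheaves are locally Moyal--Weyl
algebras over their rings of parameters.

Let $V$ be the product of the image in $\Sigma$ of a ball about the origin
with a polydisc in $\bbC^{2d-2}$. Let $\pi:\widetilde V\to V$ be its
resolution. Then
\[
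H^2(\widetilde V;\bbC)=\fh,\qquad H^i(\widetilde V;\cO)=0\ \ (i>0),\qquad
H^1(V_\reg;\bbC)=H^2(V_\reg;\bbC)=0 .
\]
Take the products of $\widetilde Q$ and $Q$ with the Moyal--Weyl algebra of
the polydisc, and specialize at $\hbar=t$. For $\lambda\in s\fh[[s]]$ we get a
quantization $\bbB_\lambda$ of $\widetilde V$. For $p\in s\bbC^r[[s]]$ we get
a quantization of $V_\reg$, whose direct image on $V$ we call $\bbA_p$. The
two sheaves $\pi_*\bbB_\lambda$ and $\bbA_{q(\lambda)}$ agree on $V_\reg$, so
by Lemma \ref{lem:basic}(2)
\begin{equation}\label{eq:push}
\pi_*\bbB_\lambda=\bbA_{q(\lambda)} .
\end{equation}
The map $q$ is finite of degree $|W|$. So every $p$ has the form $q(\lambda)$
once the level is multiplied by $|W|!$. In particular $\bbA_p\to\cO_V$ is
onto, and $\bbA_p$ is a quantization of $V$.

At every level we have
\begin{equation}\label{eq:period}
\theta(\bbB_\lambda)=\lambda/t .
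\end{equation}
Indeed, the construction of Lemma \ref{lem:MC}(3) can be carried out over
$\bbC[[\lambda,\hbar]]$, comparing the family $\bbB_\lambda$ with the constant
family $\bbB_0$. It commutes with specialization. By Theorem \ref{thm:twist},
$t\theta(\bbB_\lambda)$ is then the value at $(\lambda,t)$ of a fixed power
series. That series is determined by its values at level one with
$\lambda\in t\fh[[t]]$, where \eqref{eq:period} is known. By Corollary
\ref{cor:class}, every quantization of $\widetilde V$ is isomorphic to exactly
one $\bbB_\lambda$.

\begin{prop}\label{prop:klein}
Every quantization $\bbA$ of $V$ is isomorphic to exactly one $\bbA_p$. Every
automorphism of $\bbA$ has the form $e^{\ad a}$ with $a\in\fg(V)$.
\end{prop}
\begin{proof}
Since $H^1(V_\reg;\fz)=0$, a section of $\fg/\fz$ over $V_\reg$ lifts to
$\fg(V_\reg)=\fg(V)$. This proves the second assertion.

Cover $V_\reg$ by contractible Stein Darboux charts. By Corollary
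\ref{cor:class}, every quantization is standard on each chart, so it is given
by a cocycle of transition maps. Suppose that two quantizations $\bbA'$,
$\bbA''$ of $V$ have cocycles which agree modulo $s^m$. Their discrepancy in
order $s^m$ is a cocycle of locally Hamiltonian vector fields. It defines a
class
\[
\xi\in H^1(V_\reg;\cO/\bbC)=H^1(V_\reg;\cO).
\]
This class vanishes exactly when the cocycles can be made to agree modulo
$s^{m+1}$ by changes of trivialization which are the identity modulo $s^m$.

We claim that $\xi$ lies in the space
\[
T=\{\eta\in H^1(V_\reg;\cO):\ \{f,\eta\}=0\text{ for all }f\in\cO(V)\}.
\]
Lift $f$ to $\bbA'(V)$ and reduce modulo $s^m$. The result is a section of
$\bbA''_m$ over $V_\reg$. By Lemma \ref{lem:basic} it extends to $V$ and lifts
to $\bbA''(V)$. In each chart the two lifts differ by a multiple of $s^m$. The
leading coefficients of these differences form a cochain whose coboundary
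represents $\pm\{f,\xi\}$. This proves the claim.

Next we show that $\dim T\le r$. Let $x,y$ be the coordinates on $\bbC^2$ and
$z$ those on the polydisc. A class $\eta\in H^1(V_\reg;\cO)$ is represented by
a unique $\Gamma$-invariant Laurent series
$\sum_{a,b\ge1}h_{ab}(z)x^{-a}y^{-b}$. Suppose that $\eta\in T$. Taking for
$f$ the coordinates $z$, we see that the $h_{ab}$ are constant. So $\eta$ is
determined by the linear form
$g\mapsto\operatorname{Res}(g\,\eta\,dx\wedge dy)$ on $\bbC[\Sigma]$.
Integration by parts shows that this form vanishes on Poisson brackets. The
bound follows from \cite{AL}.

For $v\in\bbC^r$, the cocycles of $\bbA_{p+s^mv}$ and $\bbA_p$ agree modulo
$s^m$. Their discrepancy $\xi(v)\in T$ is the derivative of the cocycle of $Q$
at $p=0$, $\hbar=0$ in the direction $v$. It is linear in $v$ and does not
depend on $p$ or $m$. Suppose that $\xi(v)=0$. Then the first order
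commutative deformation of $V$ defined by $v$ is trivial on $V_\reg$, and
hence on $V$ by normality. Since $Q/\hbar Q$ is semiuniversal, $v=0$. Thus
$v\mapsto\xi(v)$ is an isomorphism $\bbC^r\to T$.

We can now construct $p$. The cocycles of $\bbA$ and $\bbA_0$ agree modulo
$s$. Suppose that those of $\bbA$ and $\bbA_p$ agree modulo $s^m$, and write
their discrepancy as $\xi(v)$. After a change of trivializations, the cocycles
of $\bbA$ and $\bbA_{p+s^mv}$ agree modulo $s^{m+1}$. In the limit we get
$\bbA\cong\bbA_p$ on $V_\reg$, and hence on $V$.

Finally, let $\psi:\bbA_p\to\bbA_{p'}$ be an isomorphism, where
$p'\equiv p+s^mv$ modulo $s^{m+1}$. Modulo $s^m$ the two cocycles agree, and
$\log\psi$ defines a section of $\fg/(\fz+s^{m-1}\fg)$ over $V_\reg$. This
section lifts to some $a\in\fg(V)$, by Lemma \ref{lem:basic} and because
$H^1(V_\reg;\bbC)=0$. The isomorphism $\psi\,e^{-\ad a}$ is the identity
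modulo $s^m$. So $\xi(v)=0$ and $v=0$. By induction on $m$, $p=p'$.
\end{proof}

\begin{remark}
Roots of $t$ cannot be avoided. In type $A_1$ we have $q(\lambda)=\lambda^2$.
The quantization of level one with $p=t$ lifts to $\widetilde V$ only with
$\theta=\pm t^{-1/2}$.
\end{remark}

\subsection{Lifting to the terminalization}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\bbA$ be a quantization of $X$. A \emph{lift} of $\bbA$ over an open set
$V$ is a quantization $\bbB$ of $\pi^{-1}V$ together with an isomorphism
$\pi_*\bbB\cong\bbA|_V$. There is at most one isomorphism between two lifts,
since it is prescribed over the dense open set $V_\reg$. So lifts which are
locally isomorphic on overlaps glue.

\emph{Step 1: a lift over $X\setminus Z$.}
Only finitely many Kleinian types occur. Multiply the level by the numbers
$|W|!$ for these types. Choose a total order on $K$ which makes it an ordered
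$\bbQ$-vector space. Call an element of
$H^2(\widetilde\Sigma;\bbQ)\otimes_\bbQ K$ \emph{dominant} if its value on
every exceptional curve is $\geq0$. The exceptional curves are the simple
roots. As for real coefficients, every $W$-orbit contains exactly one dominant
element. Call a lift $\bbB$ dominant if $t\theta(\bbB)$ is $\geq0$ on every
curve contracted by $\pi$. This condition does not involve any choice of
charts.

Let $V$ be a neighbourhood, as in \ref{ss:klein}, of a singular point of
$X\setminus Z$. By Proposition \ref{prop:klein}, $\bbA|_V\cong\bbA_p$. Let
$\lambda$ be the dominant element with $q(\lambda)=p$. By \eqref{eq:push} and
\eqref{eq:period}, $\bbB_\lambda$ is a dominant lift.

Any other dominant lift over $V$ has underlying quantization $\bbB_{\lambda'}$
with $\lambda'$ dominant. By the uniqueness of $p$ we have $q(\lambda')=p$, so
$\lambda'=\lambda$. The two identifications with $\bbA|_V$ differ by an
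automorphism $e^{\ad a}$, where
$a\in\frac st\bbA(V)=\frac st\bbB_\lambda(\widetilde V)$. This automorphism
comes from an automorphism of $\bbB_\lambda$, so the two lifts are isomorphic.
The same argument applies to arbitrarily small $V$. Hence the dominant lifts
glue to a lift $\bbB^\circ$ over $X\setminus Z$.

\emph{Step 2: extension across $\pi^{-1}Z$.}
Let $V$ be a connected Stein neighbourhood of a point of $Z$. Put
$\widetilde V=\pi^{-1}V$ and $\widetilde V^\circ=\pi^{-1}(V\setminus Z)$. By
\ref{ss:term} and \eqref{eq:depth},
\[
H^i(\widetilde V_\reg;\cO)=H^i(\widetilde V;\cO)=0\quad(i=1,2),\qquad
H^1(\widetilde V^\circ;\cO)=H^1(V\setminus Z;\cO)=0 .
\]
The complement of $\widetilde V^\circ$ in the manifold $\widetilde V_\reg$ has
complex codimension at least $2$. So
$H^2(\widetilde V_\reg;\fz)=H^2(\widetilde V^\circ;\fz)$.

By \cite{NT2}, $\widetilde V_\reg$ has a quantization $\bbB'$. By Corollary
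\ref{cor:class} we can choose it so that $\theta(\bbB')=\theta(\bbB^\circ)$ on
$\widetilde V^\circ$, and then $\bbB'\cong\bbB^\circ$ on $\widetilde V^\circ$.
The direct image of $\bbB'$ is a quantization of $\widetilde V$. By Lemma
\ref{lem:basic}(2) it coincides with the direct image of $\bbB^\circ$. Hence
the direct image $\bbB$ of $\bbB^\circ$ on $Y$ is a quantization of $Y$. The
isomorphism $\pi_*\bbB\cong\bbA$ extends across $Z$ by the same lemma.

\emph{Step 3: the formula.}
By Lemma \ref{lem:H2}, $\theta(\bbB)$ extends to $Y$. We saw before Theorem
\ref{thm:Ahat} that the extension is unique. Theorems \ref{thm:A}(3) and
\ref{thm:Ahat} now give
\[
\tau(\bbA)=\pi_*\tau(\bbB)=\pi_*\bigl(e^{\theta(\bbB)}\frown\Ahat(Y)\bigr).
\]
The restriction of $\Ahat(Y)$ to $Y_\reg$ is given by Proposition
\ref{prop:smooth}.

\emph{Step 4: existence.}
By \eqref{eq:depth}, $H^i(Y_\reg;\cO)=H^i(Y;\cO)$ for $i=1,2$. If $X$ is
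affine, these groups vanish. If $X$ is projective, $H^i(Y;\bbC)$ maps onto
them, because rational singularities are Du Bois \cite{Ko}. In both cases
$Y_\reg$ has a quantization by \cite{NT2}. Its direct images are quantizations
of $Y$ and of $X$.
\end{proof}

\subsection{The class $\Ahat(Y)$ of a primitive symplectic variety}
Let $Y$ be a projective $\bbQ$-factorial terminal symplectic variety. Assume
that it is \emph{primitive}, that is, $H^1(Y;\cO)=0$ and
$H^0(Y_\reg;\Omega^2)=\bbC\omega$. Then $\dim H^2(Y;\cO)=1$. Moreover, the
Fujiki relation holds \cite{Ma,BL}: the polynomial $\int_Y\alpha^{2d}$ on
$H^2(Y;\bbC)$ is a nonzero multiple of the $d$-th power of a quadratic form
$q_Y$ of rank at least $3$. Regard $c_2=c_2(TY_\reg)$ as an element of
$H^\BM_{4d-4}(Y_\reg)=H_{4d-4}(Y)$.

For smooth $Y$ the following formula is due to Hitchin and Sawon \cite{HS} and
Nieper \cite{Ni}. Fu and Menet \cite{FM} extended the result of \cite{HS} to
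orbifolds. These proofs use Rozansky--Witten invariants.

\begin{thm}\label{thm:HS}
For every $\alpha\in H^2(Y;\bbC)$ with $\int_Y\alpha^{2d}\ne0$,
\[
\deg\bigl(e^\alpha\frown\Ahat(Y)\bigr)=\frac{\int_Y\alpha^{2d}}{(2d)!}
\left(1+\frac{2d-1}{12}\cdot
\frac{\langle\alpha^{2d-2},c_2\rangle}{\int_Y\alpha^{2d}}\right)^{d}.
\]
If $Y$ has isolated singularities, then $\Ahat(Y)$ is determined by this
formula and by $\Ahat(TY_\reg)$, and it is a rational class.
\end{thm}
\begin{proof}
Let $P(\alpha)$ be the left hand side. It is a polynomial of degree $2d$ with
complex coefficients. Let $\bbB$ be a quantization of $Y$, and put
$\theta=\theta(\bbB)$. Then $P(\theta+\alpha)=\deg(e^\alpha\frown\tau(\bbB))$.
The class $\tau(\bbB)$ has no components of degree less than $2d$. So all
partial derivatives of $P$ of order less than $d$ vanish at the $K$-point
$\theta$.

Choose a line $E\subset H^2(Y;\bbC)$ which maps onto $H^2(Y;\cO)$. By Lemma
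\ref{lem:MC}(2) and Theorem \ref{thm:twist}, we can change the coordinates of
$\theta$ modulo $E$ by arbitrary elements of $\frac stS$. The field $K$ has
infinite transcendence degree over $\bbC$. So we may assume that these
$b_2(Y)-1$ coordinates are algebraically independent over $\bbC$.

The complex polynomials which vanish at $\theta$ then form a prime ideal of
height at most one. This ideal contains $P$, so it is generated by an
irreducible polynomial $g$. Since $g$ divides all derivatives of $P$ of order
less than $d$, the power $g^d$ divides $P$.

The leading form of $P$ is a multiple of $q_Y^d$, and $q_Y$ is irreducible.
Hence $g$ has degree $2$, and
\[
P=a\,(q_Y+\ell+k)^d
\]
for a linear form $\ell$ and constants $a$, $k$. The components of $\Ahat(Y)$
in degrees $4d-2$ and $4d-4$ are determined on $Y_\reg$, where they are $0$
and $c_2/24$. The first gives $\ell=0$. The second gives
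\[
\frac{d\,k}{q_Y(\alpha)}\cdot\frac{\int_Y\alpha^{2d}}{(2d)!}
=\frac{\langle\alpha^{2d-2},c_2\rangle}{24\,(2d-2)!}.
\]
The formula follows, and it shows that $P$ has rational coefficients.

If the singularities are isolated, then $H_i(Y)=H_i^\BM(Y_\reg)$ for $i\ge2$.
The remaining component of $\Ahat(Y)$ lies in $H_0(Y)$ and equals $P(0)$.
\end{proof}

\section{Appendix: Periodic cyclic homology of a complex space}

We prove the two facts used for Theorem \ref{thm:A}(2). They are analytic
versions of theorems of Goodwillie \cite{Go} and of Feigin and Tsygan
\cite{FT}. The use of inverse systems follows \cite{CHW}. Chains of the
structure sheaf of an arbitrary complex space are defined as in
\ref{ss:chains}.

\subsection{Nilpotent thickenings}

\begin{lemma}\label{lem:goodwillie}
Let $X\subset X'$ be a closed complex subspace defined by a nilpotent ideal.
Then $CC^\per_\bullet(\cO_{X'})\to CC^\per_\bullet(\cO_X)$ is an isomorphism.
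So is $\sigma:CC^\per_\bullet(\bbA/\bbC)\to CC^\per_\bullet(\cO_X)$, for any
quantization $\bbA$ of a symplectic space $X$.
\end{lemma}
\begin{proof}
Homotopy limits commute with each other. So in the second assertion we may
replace $\bbA$ by $\bbA_m$. In both cases we have a sheaf of algebras
$\mathcal B$, filtered by the powers of a nilpotent ideal. Over a Stein open
set these powers are closed subspaces of a nuclear Fr\'echet algebra. Let
$F^i$ be the induced filtration on chains over $\bbC$. It is finite in each
degree. By exactness of $\hot$, the quotient $F^i/F^{i+1}$ is the part of
weight $i$ in $C_\bullet(\operatorname{gr}\mathcal B)$.

The grading derivation acts on this part by $i$. Rinehart's homotopy
\cite[\S4.1]{Lod} is given by continuous operators, and shows that $i\,u$ is
null-homotopic on its cyclic complex. So $CC^\per_\bullet(F^i/F^{i+1})=0$ for
$i\ge1$. Hence
\[
CC^\per_\bullet(F^1)=\holim_i\,CC^\per_\bullet(F^1/F^i)=0 .\qedhere
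\]
\end{proof}

\subsection{The Poincar\'e lemma}

\begin{prop}\label{prop:FT}
For any complex space $X$, the cycle $1$ defines an isomorphism
$\bbC_X[u^{\pm1}]\to CC^\per_\bullet(\cO_X)$.
\end{prop}
\begin{proof}
The statement is local. Let $X$ be defined by an ideal $I$ in a manifold $M$,
and let $X_m$ be defined by $I^m$. Consider the Hochschild--Kostant--Rosenberg
maps of mixed complexes
\[
h_m:(C_\bullet(\cO_{X_m}),b,B)\to(\Omega^\bullet_{X_m},0,d).
\]

Fix $x\in X$. Put $R=\cO_{M\times M,(x,x)}$ and $E=\cO_{M,x}$. Let
$J_m\subset R$ be the ideal of $X_m\times X_m$, and put $R_m=R/J_m$ and
$E_m=E/J_mE$. The ideals $J_m$ are cofinal with the powers of $J_1$. The
projections $X_m^{p+2}\to X_m^2$ are flat, so the completed bar complex is a
flat resolution. Hence the sheaf $\cH^{-p}C_\bullet(\cO_{X_m})$ is coherent,
with stalk $\Tor_p^{R_m}(E_m,E_m)$.

By the Artin--Rees lemma, $G\mapsto\{G/J_mG\}$ is an exact functor from finite
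$R$-modules to pro-modules. Let $L\to E$ be a resolution by finite free
$R$-modules. Then $\{L/J_mL\}\to\{E_m\}$ is a pro-isomorphism on homology. The
hyper-Tor spectral sequence gives pro-isomorphisms
\[
\{\Tor_p^{R_m}(E_m,E_m)\}\cong\{H_p(L\otimes_RE_m)\}
\cong\{\Tor_p^R(E,E)\otimes_RR_m\}=\{\Omega^p_{M,x}/I^m\Omega^p_{M,x}\}.
\]
Under these, $h_m$ becomes the natural map to $\{\Omega^p_{X_m,x}\}$. That map
is a pro-isomorphism, because $d(I^{m+1})\subset I^m\Omega_M^1$.

Thus the kernels and cokernels of $\cH^{-p}(h_m)$ form inverse systems of
coherent sheaves which are pro-zero at each point. By coherence, they are
pro-zero on each relatively compact open set. The same then holds, in each
degree, for the cohomology sheaves of the cones of the induced maps on
$CC_\bullet$. Since $X$ has finite cohomological dimension, the homotopy limit
of these cones is zero. Together with Lemma \ref{lem:goodwillie}, this gives
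\[
CC^\per_\bullet(\cO_X)\cong\holim_m\,CC^\per_\bullet(\cO_{X_m})
\cong\prod_{j\in\bbZ}\widehat\Omega^\bullet[2j],
\]
where $\widehat\Omega^\bullet$ is the de Rham complex of $M$ completed along
$X$. This complex is a resolution of $\bbC_X$; see \cite[Chapter IV]{Ha} and
\cite{Me}. All the maps above preserve the cycle $1$, and the proposition
follows.
\end{proof}

\end{document}
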